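\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,indentfirst}
\usepackage[english]{babel}
\usepackage{hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Del}{\Delta}
\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\sig}{\sigma}
\newcommand{\ol}{\overline}
\newcommand{\ssm}{\smallsetminus}

\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{\bf Nonarithmetic ball quotients have no arithmetic pieces}
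\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Zariski dense subgroup of a lattice in $\PU(n,1)$, $n \ge 2$, has the same trace field as the lattice. It follows that a lattice sharing a Zariski dense subgroup with an arithmetic lattice is arithmetic, so the interbreeding of Gromov and Piatetski-Shapiro has no complex hyperbolic counterpart. We also show that one noncompact arithmetic totally geodesic submanifold forces a ball quotient to be arithmetic. As an application, a rational curve in a smooth toroidal compactification has at least four punctures, and at least five when the lattice is nonarithmetic.
\end{abstract}

\maketitle

\section{Introduction}

In what follows $n \ge 2$, and $\B^n$ is the unit ball in $\cc^n$ with its invariant metric of holomorphic sectional curvature $-4$. A subgroup $\Del \subset \PU(n,1)$ is \emph{Zariski dense} if it is dense in the real algebraic group $\PU(n,1)$. Its \emph{trace field} $k(\Del)$ is generated over $\qq$ by the numbers $\tr \Ad \gam$, $\gam \in \Del$.

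Gromov and Piatetski-Shapiro \cite{GPS} built nonarithmetic real hyperbolic manifolds of every dimension from pieces of incommensurable arithmetic manifolds. The fundamental group of each piece is \emph{subarithmetic}, that is, a Zariski dense subgroup of an arithmetic lattice. It has long been asked whether anything similar can be done for the ball. Their gluing cannot be copied, since $\B^n$ has no totally geodesic real hypersurfaces, but this leaves room for other ways of assembling subarithmetic groups into a lattice. Our main result excludes all of them.

\begin{theorem}\label{thm:Main}
Let $\Gam \subset \PU(n,1)$ be a lattice, uniform or not.
\begin{enumerate}
\item If $\Del \subset \Gam$ is Zariski dense, then $k(\Del) = k(\Gam)$.

\item If $\Lambda \subset \PU(n,1)$ is an arithmetic lattice and $\Gam \cap \Lambda$ is Zariski dense, then $\Gam \cap \Lambda$ has finite index in both $\Gam$ and $\Lambda$.
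\end{enumerate}
In particular, a nonarithmetic lattice has no subarithmetic subgroup.
\end{theorem}

Both statements fail in $\PO(n,1)$ for every $n$ by \cite{GPS}. We prove them in \S \ref{sec:Dense}, by applying the Schwarz lemma to the period map of a Galois conjugate of $\Gam$.

\medskip

The manifolds of \cite{GPS} also contain arithmetic totally geodesic hypersurfaces, which may have cusps. Bader--Fisher--Miller--Stover \cite{BFMS} and, for complex submanifolds, Baldi--Ullmo \cite{BU} showed that a ball quotient with infinitely many maximal totally geodesic submanifolds is arithmetic. In \S \ref{sec:Cusps} we obtain a criterion that needs only one submanifold, which can be real or complex and of any codimension.

\begin{theorem}\label{thm:Geodesic}
Let $\Gam \subset \PU(n,1)$ be a lattice. Suppose that $\B^n / \Gam$ contains an immersed totally geodesic suborbifold of real dimension at least two that is noncompact, of finite volume, and arithmetic. Then $\Gam$ is arithmetic.
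\end{theorem}

Noncompactness cannot be dropped. The nonarithmetic Deligne--Mostow threefold with weights $(3,3,3,3,5,7)/12$ contains the compact arithmetic surface with weights $(3,3,3,5,10)/12$; see \cite{DM}.

Our starting point was the work of Di Cerbo and Stover on punctured spheres \cite{DS}. Following them, we call $(X, D)$ a \emph{ball quotient compactification} if it is the smooth toroidal compactification of $\B^n / \Gam$, where $\Gam$ is torsion-free and its parabolic elements are unipotent. For $n = 2$ they showed that no smooth rational curve on $X$ meets $D$ in exactly three points. They also showed that $K_X + \alpha D$ is ample for $\alpha \in (\frac14, 1)$, and that the obstruction at $\alpha = \frac14$ comes from totally geodesic $4$-punctured spheres. It turns out that these spheres are an arithmetic phenomenon.

\begin{theorem}\label{thm:Spheres}
Let $(X, D)$ be a ball quotient compactification of dimension $n \ge 2$ with lattice $\Gam$.
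\begin{enumerate}
\item If $\phi : \pp^1 \to X$ is holomorphic and nonconstant, then $\phi^{-1}(D)$ has at least four points.

\item If it has exactly four, then $\phi$ is totally geodesic away from $D$ and $\Gam$ is arithmetic.

\item If $X \ssm D$ contains a real totally geodesic $3$-punctured sphere of finite area, then $\Gam$ is arithmetic.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:Surfaces}
If $(X, D)$ is a nonarithmetic ball quotient compactification of dimension two, then $K_X + \alpha D$ is ample for $\alpha \in (\frac15, 1)$. At most finitely many such pairs have $X$ birational to a K3 or Enriques surface.
\end{corollary}

These are proved in \S \ref{sec:Spheres}. We now describe earlier work. Nonarithmetic lattices in $\PU(n,1)$ are known only for $n = 2, 3$ \cite{Mos, DM, DPP, Der, Yu}. We do not decide whether they exist for $n \ge 4$. Substitutes for interbreeding were explored by Paupert \cite{Pau} and Wells \cite{Wel}, whose building blocks are Fuchsian and so not Zariski dense. The closest result to Theorem \ref{thm:Main} is the integrality of lattices in $\PU(n,1)$, deduced in \cite{BU, BFMS} from a theorem of Esnault and Groechenig \cite{EG}. Integrality rules out an analogue of Agol's inbreeding \cite{Ago}, where the trace field stays fixed. It does not rule out interbreeding, where the trace field of the lattice is larger than that of its pieces \cite{EM}. Theorem \ref{thm:Main}(1) closes this gap.

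Like \cite{BU, BFMS, HZ}, we use the fact that the Galois conjugates of a lattice underlie variations of Hodge structure. The idea of comparing a group with its conjugates through the Schwarz lemma comes from the theory of Fuchsian groups with a modular embedding \cite{SW}.

We end by noting that $\Lambda$ must be assumed arithmetic in Theorem \ref{thm:Main}(2). The question of when two lattices can meet in a Zariski dense subgroup of infinite index is discussed in \cite{Fis}. The following is proved in the Appendix.

\begin{theorem}\label{thm:Sharp}
Let $\Gam \subset \PU(n,1)$ be a nonarithmetic lattice that is nonuniform or contains a complex reflection. Then there is a lattice $\Gam^* \subset \PU(n,1)$ such that $\Gam \cap \Gam^*$ is Zariski dense and has infinite index in both.
\end{theorem}

\section{Galois conjugates and Zariski dense subgroups}\label{sec:Dense}

We first fix notation and state the results we need. Let $V = \cc^{n+1}$ carry a Hermitian form $h$ of signature $(1, n)$, so that $\B^n$ is the set of positive lines. We use the same letter for a lattice and its preimage in $\SU(V)$. If $\gam$ is loxodromic with translation length $\ell(\gam)$, then $e^{2 \ell(\gam)}$ is an eigenvalue of $\Ad \gam$. For a nonelementary group, the pairs of fixed points of loxodromic elements are dense among all pairs of points of the limit set.

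For a field automorphism $\sig$ of $\cc$, let $\rho_\sig : \Gam \to \SL(V)$ be obtained by applying $\sig$ to matrix entries. It is injective, and it sends Zariski dense subgroups to Zariski dense subgroups of $\SL(V)$.

A \emph{variation of Hodge structure} for a representation $\rho$ of $\Gam$ on $V$ consists of an invariant Hermitian form $h'$ and an equivariant family of $h'$-orthogonal decompositions
\[
V = \bigoplus_p E^p_x, \qquad x \in \B^n.
\]
One requires that $h'$ be definite on the $E^p$ with alternating signs, that each $F^p = \bigoplus_{j \ge p} E^j$ vary holomorphically, and that the derivatives of sections of $F^p$ lie in $F^{p-1}$. These derivatives define the Higgs field $\theta : E^p \to E^{p-1} \otimes \Omega^1$, which satisfies $\theta \wedge \theta = 0$. Making all signs of $h'$ positive gives the Hodge norm $\| \cdot \|_x$.

\begin{theorem}[Vinberg \cite{Vin}]\label{thm:Vinberg}
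Let $\Del \subset \PU(n,1)$ be Zariski dense. Then $k = k(\Del)$ is unchanged on passing to a subgroup of finite index, and there is a unique $k$-structure $\mathbf{G}_\Del$ on $\PU(n,1)$ with $\Del \subset \mathbf{G}_\Del(k)$.
\end{theorem}

\begin{theorem}\label{thm:Input}
Let $\Gam \subset \PU(n,1)$ be a lattice with trace field $k$.
\begin{enumerate}
\item Every $\rho_\sig$ admits a variation of Hodge structure.

\item The field $k$ is a totally real number field, and a subgroup of finite index in $\Gam$ lies in $\mathbf{G}_\Gam(\mathcal{O}_k)$. The lattice is arithmetic exactly when it is commensurable with $\mathbf{G}_\Gam(\mathcal{O}_k)$.
\end{enumerate}
\end{theorem}

Part (1) follows from local rigidity of $\Gam$ and the work of Simpson and Mochizuki \cite{Sim, Moc}; see \cite[\S 4.2]{BU} or \cite[\S 2.2]{HZ}. It is usually stated for a suitable subgroup of finite index, which we may take to be normal. Since a variation on an irreducible local system is unique up to a shift of indices \cite[\S 1]{Del}, it is then equivariant for all of $\Gam$. For part (2), see \cite[Thm.\ 1.5]{BFMS} and \cite[\S 12.2]{DM}.

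When the conjugate form again has signature $(1,n)$, the variation gives an equivariant map $\B^n \to \B^n$. A priori this map is only harmonic, and the following lemma supplies what we need for the Schwarz lemma. The dichotomy at the start of its proof goes back to Carlson--Toledo \cite{CT}; compare also \cite{DP} for real hyperbolic targets.

\begin{lemma}\label{lem:Holomorphic}
Let $\rho$ be isomorphic to $\rho_\sig$ or its dual, and suppose that $\rho(\Gam)$ preserves $h$. Then there is a $\rho$-equivariant map $f : \B^n \to \B^n$ that is holomorphic or antiholomorphic.
\end{lemma}

\begin{proof}
Take a variation of Hodge structure for $\rho$. By irreducibility its form is a real multiple of $h$, and no proper nonzero $F^p$ is constant. Thus the nonzero $E^p$ have consecutive indices, with nonzero Higgs fields between them. Exactly one of them is $h$-positive, and it is a line. After a shift,
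\[
V = E^2 \oplus E^1 \oplus E^0, \qquad \dim E^1 = 1.
\]
Put $f(x) = E^1_x$. This is holomorphic if $E^2 = 0$ and antiholomorphic if $E^0 = 0$. We suppose that both are nonzero and derive a contradiction. For this we may assume that $\Gam$ is neat.

In local frames, $\theta|_{E^2}$ and $\theta|_{E^1}$ are a nonzero row and a nonzero column of $1$-forms. Since $\theta \wedge \theta = 0$, all these forms are proportional. Let $a = \dim E^2$ and $r = \binom{n+1}{a} \ge 3$. Then
\[
\psi : \B^n \to \pp\big({\textstyle\bigwedge^a} V\big) = \pp^{r-1}, \qquad \psi(x) = {\textstyle\bigwedge^a} F^2_x,
\]
is an equivariant holomorphic map of generic rank one. Its image is in no hyperplane, because $\bigwedge^a V$ is irreducible. Let $t$ be a nonconstant ratio of two coordinates of $\psi$, and let $\mathcal{K}$ be the field of meromorphic functions $g$ on $\B^n$ with $dg \wedge dt = 0$. This field contains all ratios of coordinates of $\psi$, and it is stable under $\Gam$ and under $d/dt$.

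We claim that $\mathcal{K}$ contains a nonconstant $\Gam$-invariant function. Near a general point, $\psi$ traces a curve $[y(t)]$. If $y$ is scaled to have Wronskian $1$, then
\begin{equation}\label{eq:ODE}
y^{(r)} + p_2\, y^{(r-2)} + \cdots + p_r\, y = 0
\end{equation}
with $p_i \in \mathcal{K}$, and projective transformations of the curve do not change the $p_i$. We use the classical Wilczynski invariants $\Theta_3, \dots, \Theta_r$ \cite[Ch.\ II]{Wil}. These are polynomials in the $p_i$ and their derivatives such that $\Theta_j\, dt^j$ is independent of the parameter $t$, and they all vanish only for a rational normal curve.

If they all vanished, the Zariski closure of $\psi(\B^n)$ would be a curve in the Grassmannian invariant under $\SL(V)$, which is impossible. So fix $j$ with $\Theta_j \neq 0$, and choose a local parameter $s$ with $ds^j = \Theta_j\, dt^j$. It is unique up to translation and multiplication by $j^{th}$ roots of unity. If we now write \eqref{eq:ODE} in the parameter $s$, the powers $p_i^j$ are well-defined $\Gam$-invariant elements of $\mathcal{K}$.

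Suppose they are all constant, and let $Y$ be the matrix with columns $y, y', \dots, y^{(r-1)}$. Then $A = Y' Y^{-1}$ is locally constant, nonzero, and traceless. The line $\cc A$ is independent of the choices and depends meromorphically and equivariantly on $x$. It is therefore constant and invariant under $\rho(\Gam)$, hence under $\SL(V)$. This contradicts Schur's lemma, and the claim follows.

Let $g \in \mathcal{K}$ be nonconstant and invariant. The quotient $M = \B^n / \Gam$ becomes a normal projective variety after adding finitely many points \cite{Mok}. As $n \ge 2$, Levi's extension theorem shows that $g$ is a rational function on $M$. By Stein factorization, a Zariski open subset of $M$ is a topological fiber bundle over a curve, with smooth connected fibers on which $g$ is constant. Its fundamental group surjects onto $\Gam$. Hence the fundamental group of a fiber $Z$ has normal image $\Gam_Z \subset \Gam$.

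The group $\Gam_Z$ is nontrivial. Otherwise $Z$ would lift to $\B^n$, whereas $Z$ has positive dimension and bounded holomorphic functions on it are constant. Being normal, $\Gam_Z$ is then Zariski dense. On the other hand, $\psi$ is constant on a component of the preimage of $Z$, since $g \in \mathcal{K}$. Thus $\rho(\Gam_Z)$ preserves a proper subspace $F^2_x$, which is the desired contradiction.
\end{proof}

\begin{lemma}\label{lem:Commute}
Let $f : \B^n \to \B^n$ be holomorphic or antiholomorphic. If $f$ commutes with a Zariski dense discrete group $\Del$, then $f$ is an isometry.
\end{lemma}

\begin{proof}
By the Schwarz lemma, $f$ is $1$-Lipschitz. If $x$ is on the axis of a loxodromic $\gam \in \Del$, then
\[
d(f(x), \gam f(x)) \le d(x, \gam x) = \ell(\gam),
\]
so $f(x)$ is on the axis too. A $1$-Lipschitz map of a line that commutes with a nontrivial translation is a translation. Passing to limits, $f$ acts by a translation on every geodesic with both endpoints in the limit set $L$ of $\Del$.

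Two geodesics ending at $\xi \in L$ can be parametrized so that the distance between them tends to zero. As $f$ is $1$-Lipschitz, it moves both toward $\xi$ by the same signed amount $s(\xi)$. We have $s(\xi) + s(\eta) = 0$ for all distinct $\xi, \eta \in L$. Since $L$ has at least three points, $s = 0$. In particular, $f$ has a fixed point.

The fixed set of the holomorphic map $f \circ f$ is the intersection of $\B^n$ with an affine subspace \cite[Thm.\ 8.2.3]{Rud}. It is nonempty and $\Del$-invariant, so it is all of $\B^n$. Therefore $f$ has a $1$-Lipschitz inverse, and the lemma follows.
\end{proof}

The main theorem is now a short step away.

\begin{proof}[Proof of Theorem \ref{thm:Main}]
For (1), it suffices to show that an automorphism $\sig$ of $\cc$ fixing $k(\Del)$ pointwise also fixes $k(\Gam)$ pointwise. The representations $\Ad$ and $\Ad \circ \rho_\sig$ of $\Del$ are irreducible and have the same character, so they are isomorphic. An isomorphism between them normalizes the common Zariski closure $\PGL(V)$ of their images. Every algebraic automorphism of $\PGL(V)$ is inner, up to duality. Hence there is a representation $\rho$ of $\Gam$, isomorphic to $\rho_\sig$ or its dual, such that $\rho(\gam)$ is $\gam$ times a root of unity for all $\gam \in \Del$.

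By Theorem \ref{thm:Input}(1), $\rho(\Gam)$ preserves a nondegenerate Hermitian form. This form is $\Del$-invariant, so it is a multiple of $h$. Lemma \ref{lem:Holomorphic} now gives a $\rho$-equivariant map $f$. It commutes with $\Del$, so it is an isometry by Lemma \ref{lem:Commute}. Thus $\rho(\gam) = f \gam f^{-1}$ as isometries for every $\gam \in \Gam$, and
\[
\sig(\tr \Ad \gam) = \tr \Ad \rho(\gam) = \tr \Ad \gam.
\]
This proves (1).

For (2), put $\Del = \Gam \cap \Lambda$. By (1), the three groups $\Gam$, $\Del$, $\Lambda$ have the same trace field $k$. The uniqueness in Theorem \ref{thm:Vinberg} gives $\mathbf{G}_\Gam = \mathbf{G}_\Del = \mathbf{G}_\Lambda$. Since $\Lambda$ is commensurable with $\mathbf{G}_\Lambda(\mathcal{O}_k)$, Theorem \ref{thm:Input}(2) shows that $\Del$ has finite index in $\Gam$. Then $\Del$ is a lattice, so it has finite index in $\Lambda$ as well.
\end{proof}

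\section{Galois conjugates near a cusp}\label{sec:Cusps}

Here we prove Theorem \ref{thm:Geodesic}. We have no control on the signature of the conjugate form, so we work with Hodge norms rather than with maps between balls.

Fix a cusp $\xi$ of $\Gam$, and use Siegel coordinates
\[
\B^n = \left\{ (\zeta, z) \in \cc \times \cc^{n-1}\ :\ u = \mathrm{Im}\, \zeta - |z|^2 > 0 \right\}
\]
with $\xi$ at infinity. The unipotent elements of $\Gam$ fixing $\xi$ form a lattice $\Gam_\xi$ in the Heisenberg group. They preserve $u$ and act by
\[
(\zeta, z) \mapsto (\zeta + l_\gam(z),\, z + \lambda_\gam),
\]
where $l_\gam$ is affine and the $\lambda_\gam$ form a lattice in $\cc^{n-1}$. We scale so that the center of $\Gam_\xi$ is generated by $T(\zeta, z) = (\zeta + 1, z)$. On a geodesic ray ending at $\xi$ with arclength $s$, the coordinates $z$ and $\mathrm{Re}\, \zeta$ are constant and $u$ is a multiple of $e^{2s}$.

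Fix $\rho = \rho_\sig$ and a variation of Hodge structure for it, with form $h'$. The operator $N = \log \rho(T)$ has rank one and square zero. Its image is an isotropic line $\cc v$ and its kernel is $v^\perp$. Set $U = v^\perp / \cc v$. Each $\gam \in \Gam_\xi$ fixes $v$ and acts on $V / \cc v$ by
\begin{equation}\label{eq:Heisenberg}
w \mapsto w + h'(w, v)\, \mu_\gam,
\end{equation}
where the vectors $\mu_\gam$ span $U$. Indeed, these are statements of linear algebra that hold for $\sig = \mathrm{id}$ and are preserved by $\sig$.

We use the following results of Schmid \cite[Thms.\ 4.12, 6.6, 6.16]{Sch}, which apply to a complex variation on adding its complex conjugate. With $q = e^{2 \pi i \zeta}$, the Hodge filtration is
\[
F(\zeta, z) = e^{\zeta N} \Psi(q, z),
\]
where $\Psi$ is holomorphic across $q = 0$. The limit filtration $F_\infty(z) = \Psi(0, z)$ satisfies Griffiths transversality. It places the lines $\cc v$ and $V / v^\perp$ in consecutive levels, which we normalize to be $0$ and $1$, and it induces on $U$ a Hodge structure polarized by $h'$. Finally, the only vectors whose Hodge norm tends to zero along a ray ending at $\xi$ are the multiples of $v$. Note that equivariance gives
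\begin{equation}\label{eq:Limit}
F_\infty(z + \lambda_\gam) = e^{-l_\gam(z) N} \rho(\gam) F_\infty(z), \qquad \gam \in \Gam_\xi.
\end{equation}

\begin{lemma}\label{lem:WeightOne}
The Hodge structure on $U$ is independent of $z$, and $V = E^1 \oplus E^0$.
\end{lemma}

\begin{proof}
The Hodge structures on $U$ define a horizontal map from $\cc^{n-1}$ to a period domain, and such a map is constant. Choose locally a holomorphic section $e(z)$ of $F^1_\infty$ with $h'(e, v) = 1$. Its class in $V / \cc v$ is well defined modulo $F^1 U$, and its derivatives lie in $F^0 U$ by transversality. So this class is constant modulo $F^0 U$. By \eqref{eq:Heisenberg} and \eqref{eq:Limit}, every $\mu_\gam$ lies in $F^0 U$. Hence $U = F^0 U$. The same argument for the dual variation gives $F^2 U = 0$. Thus $F_\infty$, and therefore $F$, has only the levels $0$ and $1$.
\end{proof}

Choose the sign of $h'$ so that $E^1$ is positive. The period domain is then a ball $\{\|Z\| < 1\}$ of rectangular matrices for the operator norm. The Hodge norms at $0$ and at $Z$ differ by a factor of at most $\big((1 + \|Z\|) / (1 - \|Z\|)\big)^{1/2}$. The Schwarz lemma and homogeneity therefore give
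\begin{equation}\label{eq:Lipschitz}
\|w\|_y \le e^{d(x,y)} \|w\|_x \qquad \textrm{for all } w \in V \textrm{ and } x, y \in \B^n.
\end{equation}
Scale $v$ so that $N w = -\frac{\epsilon i}{2}\, h'(w, v)\, v$ with $\epsilon = \pm 1$, and define the \emph{conjugate height}
\[
u_\sig(x) = \frac{2}{\|v\|_x^2} = \min \left\{ h'(e, e)\ :\ e \in E^1_x,\ h'(e, v) = 1 \right\}.
\]
The two expressions agree because the Hodge components of the isotropic vector $v$ have equal norms. The function $u_\sig$ is $\Gam_\xi$-invariant, and $u_{\mathrm{id}} = u$.

\begin{lemma}\label{lem:Height}
We have $u_\sig \ge u$, and $u_\sig$ is superharmonic on each half-plane $\{z = z_0\}$. There is a constant $c \ge 0$, independent of $z$, such that $u_\sig - u \to c$ as $q \to 0$.
\end{lemma}

\begin{proof}
For a subspace $P \not\subset v^\perp$ with $h'$ positive definite on $P \cap v^\perp$, let $m(P)$ be the minimum of $h'(e,e)$ over $e \in P$ with $h'(e, v) = 1$. This is continuous in $P$, it is defined at $F^1_\infty(z)$, and
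\[
m(e^{\zeta N} P) = m(P) + \epsilon\, \mathrm{Im}\, \zeta.
\]
Since $u_\sig > 0$, we must have $\epsilon = 1$. Hence $u_\sig - u$ tends to the periodic function
\[
c(z) = m(F^1_\infty(z)) + |z|^2.
\]
Choose an isotropic $e_0$ with $h'(e_0, v) = 1$, and identify $U = U^1 \oplus U^0$ with $\{e_0, v\}^\perp$. Then $F^1_\infty(z)$ is spanned by vectors
\[
e_0 + b(z) + \alpha(z)\, v \quad \textrm{and} \quad w + \beta_z(w)\, v \quad (w \in U^1),
\]
for unique entire functions $b$, $\alpha$, $\beta$ with values in $U^0$, $\cc$, $(U^1)^*$. They have polynomial growth by \eqref{eq:Limit}, since $\rho(\Gam_\xi)$ is unipotent. So they are polynomials. The vectors of the second kind have constant Gram matrix, hence $c(z)$ is a polynomial in $z$ and $\ol{z}$. Being periodic, it is constant.

Along a ray ending at $\xi$, the ratio $u_\sig / u$ is nonincreasing by \eqref{eq:Lipschitz}, and it tends to $1$. Thus $u_\sig \ge u$ and $c \ge 0$.

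Finally, write $v = v_1 + v_0$ with $v_p \in E^p$, and put $\varphi = 1/u_\sig = \|v_1\|^2 = \|v_0\|^2$. Let $\partial = \partial / \partial \zeta$, and write $\theta$ for $\theta(\partial)$. Since $v$ is flat, the curvature formula for Hodge bundles gives
\[
|\partial \varphi| = |\langle \theta v_1, v_0 \rangle|, \qquad \partial \ol{\partial} \varphi = \|\theta v_1\|^2 + \|\theta^* v_0\|^2.
\]
Applying Cauchy--Schwarz twice yields $\varphi\, \partial \ol{\partial} \varphi \ge 2 |\partial \varphi|^2$, which says that $1 / \varphi$ is superharmonic.
\end{proof}

The next lemma is a boundary Schwarz lemma in the spirit of Burns and Krantz \cite{BK}.

\begin{lemma}\label{lem:Equality}
If $u_\sig = u$ along one ray ending at $\xi$, then $\sig$ fixes $k(\Gam)$ pointwise.
\end{lemma}

\begin{proof}
The hypothesis gives $c = 0$. For each fixed $z$, the function $u_\sig - u$ is then nonnegative and superharmonic on a punctured $q$-disk, and it tends to zero at the puncture. The singularity is removable, so the function vanishes by the minimum principle. Hence $u_\sig = u$ on all of $\B^n$.

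The real span of the $\rho(\Gam)$-orbit of $v \otimes \ol{v}$ is the space of traceless Hermitian tensors. This is the irreducible representation $\Ad \circ \rho$ on $\mathfrak{su}(h')$. Sending $w \otimes \ol{w}$ to the function $x \mapsto \|w\|_x^2$ is linear, equivariant, and nonzero. It therefore identifies $\Ad \circ \rho$ with the span of the $\Gam$-translates of $1/u_\sig$. In the same way, $\Ad$ is the span of the translates of $1/u$. The two representations are thus isomorphic, and so have the same traces.
\end{proof}

This yields an arithmeticity criterion in terms of lengths.

\begin{proposition}\label{prop:Lengths}
Suppose that $\Gam$ has a nonelementary subgroup $\Del$ that contains a parabolic element, and that $\cosh 2 \ell(\gam) \in \qq$ for all loxodromic $\gam \in \Del$. Then $\Gam$ is arithmetic.
\end{proposition}

\begin{proof}
Let $\xi$ be the fixed point of a parabolic element of $\Del$, let $\sig$ be any automorphism of $\cc$, and keep the notation above. For loxodromic $\gam \in \Del$ of length $\ell$, the operator $\Ad \rho(\gam)$ has the eigenvalue $\sig(e^{2 \ell}) = e^{\pm 2 \ell}$. The spectrum of $\rho(\gam)$ is stable under $\lambda \mapsto \ol{\lambda}^{-1}$. Hence $\rho(\gam)^{-1}$ has an eigenvector $w$ whose eigenvalue has modulus at most $e^{-\ell}$. For $x$ on the axis of $\gam$ we get
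\[
\|w\|_{\gam x} = \|\rho(\gam)^{-1} w\|_x \le e^{-\ell} \|w\|_x.
\]
By \eqref{eq:Lipschitz}, the norm of $w$ is exactly a multiple of $e^{-s}$ along the axis.

Now let the oriented axes converge to a geodesic ending at $\xi$, and normalize the vectors $w$ so that a subsequence converges. We obtain a nonzero vector whose norm is a multiple of $e^{-s}$ along that geodesic. It must be a multiple of $v$. Hence $u_\sig / u$ is constant on the geodesic, and the constant is $1$ by Lemma \ref{lem:Height}. Lemma \ref{lem:Equality} shows that $\sig$ fixes $k(\Gam)$ pointwise.

Since $\sig$ was arbitrary, $k(\Gam) = \qq$. Then $\mathbf{G}_\Gam(\zz)$ is discrete in $\PU(n,1)$, and $\Gam$ is commensurable with it by Theorem \ref{thm:Input}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Geodesic}]
Let $S \subset \B^n$ be a totally geodesic subspace whose stabilizer in $\Gam$ acts on it as a nonuniform arithmetic lattice. By Godement's criterion and the Jacobson--Morozov theorem, this lattice contains the image of a finite index subgroup of $\SL_2(\zz)$ under a nontrivial homomorphism $\SL_2(\mathbb{R}) \to \mathrm{Isom}(S)$. Let $\Del$ be the preimage of that image in the stabilizer of $S$. It is nonelementary and contains parabolic elements.

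The image of $\SL_2(\mathbb{R})$ preserves a totally geodesic plane, which has curvature $-4$ or $-1$. A hyperbolic matrix with spectral radius $\lambda$ therefore has translation length $\log \lambda$ or $2 \log \lambda$. In either case $\cosh 2 \ell$ is rational for an integer matrix, and Proposition \ref{prop:Lengths} applies.
\end{proof}

\section{Punctured spheres}\label{sec:Spheres}

We recall a standard fact. Let $C$ be a sphere with $r \ge 3$ punctures. Suppose we are given a representation $\pi_1(C) \to \SU(1,m)$ that is unipotent at the punctures, together with a nonconstant equivariant holomorphic map $\widetilde{C} \to \B^m$. The canonical extension to $\pp^1$ of the pullback of the tautological line bundle has degree $d = \mathrm{Area}/\pi$, where the area is that of the pulled back metric. Thus $d$ is a positive integer. The Schwarz lemma and Gauss--Bonnet give
\begin{equation}\label{eq:Degree}
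1 \le d \le \frac{r-2}{2},
\end{equation}
with equality on the right only if the map is a totally geodesic isometric embedding.

\begin{proof}[Proof of Theorem \ref{thm:Spheres}]
The components of $D$ are abelian varieties, so $\phi(\pp^1) \not\subset D$. Let $C = \pp^1 \ssm \phi^{-1}(D)$ have $r$ punctures. Then $r \ge 3$ by hyperbolicity, and we suppose that $r \le 4$. Standard loops around the punctures map to nontrivial vertical translations in $\Gam$. Lift them to unipotent matrices $T_i$, so that $T_i - 1$ has rank one, and put $T_4 = 1$ if $r = 3$. Then
\[
T_1 T_2 = \omega\, (T_3 T_4)^{-1}
\]
for a root of unity $\omega$.

Since $n \ge 2$, the matrix $T_3 T_4$ fixes a nonzero vector. So $\omega$ is an eigenvalue of $T_1 T_2$, whose eigenvalues have the form $\lambda, \lambda^{-1}, 1, \dots, 1$. If $\omega \neq 1$, then $T_1 T_2$ is elliptic, or parabolic with a nontrivial rotation. Both are excluded in $\Gam$. Hence $\omega = 1$ and \eqref{eq:Degree} applies. It shows that $r = 4$ and that $\phi$ is totally geodesic. This proves (1) and the first half of (2).

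Let $W \subset V$ be the plane defining the complex geodesic $\widetilde{C}$. The $T_i$ act trivially on $W^\perp$, and on $W$ they generate the group uniformizing $C$. Given $\sig$, pull the variation for $\rho_\sig$ back to $C$. The invariant vectors form a subvariation by the theorem of the fixed part \cite[Thm.\ 7.22]{Sch}, and so does their orthogonal complement $\sig(W)$. This has rank two and nontrivial unipotent monodromy, so it defines a nonconstant map $\widetilde{C} \to \B^1$. By \eqref{eq:Degree}, the map is an isometry.

Consequently the actions of $\pi_1(C)$ on $\pp(W)$ and $\pp(\sig(W))$ are conjugate, and $\sig$ fixes $(\tr \gam|_W)^2$ for every $\gam \in \pi_1(C)$. These numbers are therefore rational. They equal $2 + 2 \cosh 2 \ell(\gam)$ for loxodromic $\gam$, so $\Gam$ is arithmetic by Proposition \ref{prop:Lengths}.

For (3), the finite area $3$-punctured sphere is uniformized by a subgroup of finite index in $\mathrm{PSL}_2(\zz)$, and we apply Theorem \ref{thm:Geodesic}.
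\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Surfaces}]
By Theorem \ref{thm:Spheres}, every rational curve $C$ on $X$ has $D \cdot C \ge 5$. The $K_X$-negative extremal rays of $X$ are spanned by exceptional curves of the first kind; see the proof of \cite[Thm.\ 1.2]{DS}. The divisor
\[
K_X + \tfrac15 D = \tfrac45 K_X + \tfrac15 (K_X + D)
\]
is nonnegative on these rays. It is also nonnegative on the $K_X$-nonnegative part of the cone of curves, because $K_X + D$ is nef. So it is nef by the cone theorem. As $K_X + \alpha D$ is ample for $\alpha \in (\frac14, 1)$, convexity gives the first statement.

Suppose that $X$ is obtained from a K3 or Enriques surface by $s$ blowups, and let $\chi = \chi(\mathcal{O}_X) \le 2$. Then $e(X) = 12 \chi + s$ and $K_X^2 = -s$. Proportionality and adjunction give $K_X^2 + K_X \cdot D = 3\, e(X)$, so
\[
K_X \cdot D = 36 \chi + 4 s.
\]
Numerically, $K_X$ is the sum of the total transforms of the $s$ exceptional curves. Each is an effective divisor with rational components, so $K_X \cdot D \ge 5 s$. Thus $s \le 36 \chi$ and $e(X) \le 96$. This bounds the volume, and $\PU(2,1)$ has finitely many conjugacy classes of lattices of bounded covolume \cite{Wan}.
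\end{proof}

\section*{Appendix: Incommensurable lattices with Zariski dense intersection}

We prove Theorem \ref{thm:Sharp}. The idea is that certain two-generator groups always have an antiholomorphic symmetry. For $n = 2$, such symmetries were studied by Paupert and Will \cite{PW}.

By hypothesis, $\Gam$ contains a vertical translation or a complex reflection
\[
R(w) = w + c\, h(w, v)\, v, \qquad c \neq 0.
\]
Let $\Gam'$ be the commensurator of $\Gam$ in the full isometry group of $\B^n$. It is discrete by Margulis's criterion \cite[Ch.\ IX]{Mar}. The stabilizer $\Gam'_v$ of $\cc v$ has limit set in $\pp(v^\perp)$, so it acts properly discontinuously on a nonempty open subset of $\partial \B^n$. Choose nonempty open sets $U^\pm \subset \partial \B^n$ such that no element of $\Gam'_v$ sends a point of $U^+$ into $U^-$.

Consider the loxodromic elements of $\Gam$ with attracting point in $U^+$ and repelling point in $U^-$. They form a Zariski dense set. Indeed, if $\gam$ is one of them and $g \in \Gam$ satisfies $g \gam^+ \neq \gam^-$, then so is $\gam^j g \gam^j$ for all large $j$, and the Zariski closure of this sequence contains $g$. We may therefore choose such an element $A$ with the following properties:
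\begin{enumerate}
\item its eigenvalues are distinct;
\item the vectors $v, Av, \dots, A^n v$ span $V$;
\item no scalar multiple of $A$ has spectrum stable under inversion.
\end{enumerate}

Decompose $v$ into eigenvectors of $A$,
\[
v = v_+ + v_- + v_1 + \cdots + v_{n-1},
\]
with $v_\pm$ isotropic. By (2) the summands form a basis, and none is orthogonal to $v$. A nonzero subspace invariant under $\Del = \langle A, R \rangle$ contains one of them, hence contains $v$, hence is $V$. An irreducible unbounded subgroup of $\PU(n,1)$ is Zariski dense unless it preserves a real hyperbolic $n$-space \cite{CG}, and (3) excludes this. So $\Del$ is Zariski dense.

Let $\iota$ be the antilinear involution that exchanges $v_+$ and $v_-$ and fixes each $v_i$. Checking on this basis gives
\[
h(\iota w, \iota w') = \ol{h(w, w')}, \qquad \iota v = v, \qquad \iota A \iota = A^{-1},
\]
where we use that the eigenvalues of $A$ are $\lambda$ and $\ol{\lambda}^{-1}$ on $v_\pm$ and have modulus one on the $v_i$. The first two identities give $\iota R \iota = R^{-1}$. Thus $\Gam^* = \iota \Gam \iota$ is a lattice in $\PU(n,1)$ containing $\Del$.

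If $\Gam \cap \Gam^*$ had finite index in either lattice, it would have finite index in both, and $\iota$ would lie in $\Gam'_v$. This is impossible, since $\iota$ exchanges the two fixed points of $A$. \qed

\end{document}
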